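\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\defin}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Ph}{\mathrm{Ph}}
\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
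\newcommand{\zz}{\mathbf z}
\newcommand{\zr}{\bar{\mathbf z}}
\newcommand{\ent}{^{\mathrm{in}}}
\newcommand{\ext}{^{\mathrm{out}}}

\title{On roots of shift automorphisms:\\ the groups $\Z[1/n]$ and the phenotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every $n\geq 2$, the additive group $\Z[1/n]$ embeds in the automorphism group of every infinite mixing shift of finite type. In particular, the full shift on two letters has an automorphism of infinite order with an infinite chain of square roots. This answers two questions asked by Boyle, Lind and Rudolph in 1988. We deduce that an abelian minimax group embeds in such an automorphism group if and only if it is residually finite. The automorphism comes from a partially defined reversible Turing machine. We label the paths of this machine by rational numbers and weld them into cycles, under the arithmetic constraint that governs orbit cardinalities in actions of Baumslag-Solitar groups.
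\end{abstract}

{\small\noindent\textbf{MSC-classification:} 37B10; 37B15; 20K15; 68Q04.}

\tableofcontents

\section{Introduction and statement of the results}

Given a finite alphabet $A$, the full shift is the space $A^\Z$ equipped with the shift map. The automorphism group $\Aut(X)$ of a subshift $X\subseteq A^\Z$ consists of the homeomorphisms of $X$ that commute with the shift. By the Curtis--Hedlund--Lyndon theorem \cite{Hed}, these are the reversible cellular automata on $X$.

In this introduction, $X$ is an infinite mixing shift of finite type, for instance $\{0,1\}^\Z$. Boyle, Lind and Rudolph \cite{BLR} and Kim and Roush \cite{KR} established that the group $\Aut(X)$
\begin{itemize}
\item is countable and residually finite;
\item contains all finite groups, all countable free groups and the group $\bigoplus_{\mathbb N}\Z$;
\item contains a copy of $\Aut(A^\Z)$ for every finite alphabet $A$.
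\end{itemize}
Its class of subgroups is moreover closed under direct and free products when $X$ is a full shift \cite{Sal}. Few obstructions to embedding a group in $\Aut(X)$ are known. In this article, we examine the case of the subgroups of $\Q$.

\subsection{Chains of roots}

Residual finiteness prevents $\Q$ from embedding in $\Aut(X)$. The finite type assumption matters here, since $\Q$ does embed in the automorphism group of some minimal subshift \cite{BLR}. On the other hand, the groups $\Z[1/p]$ are residually finite. This led Boyle, Lind and Rudolph to ask the following \cite[Section 3]{BLR}.
\begin{enumerate}
\item Does $\Aut(X)$ contain $\Z[1/p]$ for some prime $p$? In other words, is there an automorphism of infinite order with an infinite chain of $p$-th roots?
\item Is there at least an automorphism of infinite order which has a $k$-th root for infinitely many $k$?
\end{enumerate}
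To the best of our knowledge, both questions have remained open. Our main result answers them positively.

\begin{theoremintro}[see Theorem~\ref{thm: full shift}]\label{thintro: main}
Let $X$ be an infinite mixing shift of finite type and let $n\geq 2$. Then $\Z[1/n]$ embeds in $\Aut(X)$. Equivalently, there are automorphisms $\beta_0,\beta_1,\beta_2,\ldots$ of $X$, of infinite order, such that $\beta_{j+1}^n=\beta_j$ for every $j\geq 0$.
\end{theoremintro}

Let us give some context. The group $\Z[1/n]$ is the normal closure of $b$ in the Baumslag-Solitar group
\[
\BS(1,n)=\langle b,t\mid tbt\inv=b^n\rangle.
\]
Cyr, Franks, Kra and Petite \cite{CFKP} proved that $\BS(1,n)$ does not embed in the automorphism group of a subshift of zero entropy, and asked what happens in positive entropy. An embedding of $\BS(1,n)$ in $\Aut(X)$ would make $b$ both distorted and infinitely $n$-divisible. Callard and Salo \cite{CS} showed that the first phenomenon occurs, by constructing a distorted automorphism of a full shift. Theorem~\ref{thintro: main} shows that the second one occurs as well.

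\subsection{Abelian subgroups}

An abelian group is \defin{minimax} if it has a finitely generated subgroup whose quotient is a finite direct sum of finite cyclic groups and Prüfer groups. Within this class, residual finiteness turns out to be the only obstruction.

\begin{theoremintro}\label{thintro: minimax}
Let $X$ be an infinite mixing shift of finite type. An abelian minimax group embeds in $\Aut(X)$ if and only if it is residually finite.
\end{theoremintro}

\subsection{An example: the case of \texorpdfstring{$\Z[1/2]$}{Z[1/2]}}

For $n=2$, our automorphism is defined on an alphabet of $152$ letters. It cuts a sequence into tapes and runs a reversible Turing machine $b$ on each of them. On a finite tape, every non-trivial orbit of $b$ has a level $k\geq 0$. The orbits of level $0$ have $13$ or $35$ points, and those of level $1$ have $85$, $93$, $251$ or $275$ points.

At all levels these cardinalities $N$ are odd, so $b^{(N+1)/2}$ is a square root of $b$ on an orbit with $N$ points. One would not expect it to be given by a local rule, since $N$ grows exponentially with $k$. Yet it is. At positive levels, it can be computed as follows: move along the orbit, by a bounded number of steps, to a configuration of a recognizable form; flip one binary digit next to the head; perform one extra step if this digit was $0$; and undo the initial move. The root of order $2^j$ is obtained in the same way from $j$ digits.

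\subsection{Some ideas behind the proofs}

Our construction resembles the method used by Carderi, Gaboriau, Le Maître and Stalder \cite{CGLMS} to study the space of subgroups of Baumslag-Solitar groups. They start from partially defined actions, the pre-actions of \cite{FLMMS}, and retain only a graph whose labels record the cardinalities of the $b$-orbits. They then weld such graphs and go back to genuine actions. The one obstruction to welding is an arithmetic invariant of the labels, the \emph{phenotype}.

In our situation, the phenotype dictates that each periodic point has an orbit of cardinality prime to $n$ (Lemma~\ref{lem: phenotype}). The obvious way to give a machine a root of order $n^j$ is to let its head carry a counter modulo $n^j$. But the resulting root has orbits of cardinality divisible by $n$, so the process cannot go on forever. We get around this in three steps.

We first define a pre-action (Section~\ref{sect: pre-action}): a machine that is undefined when it meets an end of its tape in certain states. It stores a number $V\in[0,1)$ in base $n$, and keeps the $j$-th digit at a bounded distance from the head for each $j$. Along each of its basic paths, the sum of $V$ and of the elapsed time increases by a rational number which does not depend on $V$. This is the \emph{label} of the path.

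We then weld the paths into cycles (Section~\ref{sect: welding}). This only involves the labels, and reduces to one finite problem that is the same for all tapes.

Finally, we show that, after welding, decreasing $V$ by $n^{-j}$ amounts to running the machine for time $n^{-j}$ (Section~\ref{sect: roots}). The roots are therefore local.

We borrow several ideas from the theory of computation. The motion of our head is a variant of the SMART machine of Cassaigne, Ollinger and Torres-Avilés \cite{COT}, which descends from Hooper's recursive machines \cite{Hoo}. The decomposition of SMART into nested moves is also the basis of \cite{CS}, which is the work closest to ours. Seiferas and Vitányi \cite{SV} kept the digits of a counter near a moving head by permuting them recursively. Splitting a reversible adder in two halves comes from \cite{CDKM}, and the encoding of tapes by arrows is standard, see for instance \cite{KO}. All the properties that we need from these constructions are proved below.

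\subsection{Remaining questions}

We do not know whether $\BS(1,n)$ embeds in $\Aut(X)$. Our automorphism is conjugate to its $n$-th power on each finite tape, but we have no local rule for a conjugator. Nor do we know whether an automorphism of infinite order can have $p$-th roots for infinitely many \emph{primes} $p$.

\section{Preliminaries and notation}

An integer $n\geq 2$ is fixed throughout the text. Maps are composed from right to left. We use two results from the literature, and only in Section~\ref{sect: proofs}.

\begin{theorem}[\cite{BLR}, \cite{KR}]\label{thm: cited}
Let $X$ be an infinite mixing shift of finite type. Then $\Aut(X)$ is residually finite, and $\Aut(A^\Z)$ embeds in $\Aut(X)$ for every finite alphabet $A$.
\end{theorem}

\subsection{Roots and phenotype}

The $(1,n)$-\defin{phenotype} $\Ph_{1,n}(L)$ of a positive integer $L$ is its greatest divisor prime to $n$ \cite[Section 4]{CGLMS}. The proof of the next lemma is the argument by which \cite{CGLMS} detects unbounded labels in $(m,n)$-graphs.

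\begin{lemma}\label{lem: phenotype}
Let $b$ be a permutation of a finite set. There is an action of $\Z[1/n]$ in which $1$ acts as $b$ if and only if the cardinality $L$ of each $b$-orbit satisfies $\Ph_{1,n}(L)=L$. This action is then unique. On a $b$-orbit of cardinality $L$, it factors through $\Z[1/n]/L\Z[1/n]=\Z/L\Z$.
\end{lemma}

\begin{proof}
If all the cardinalities are prime to $n$, the last sentence defines an action. Conversely, consider an action, fix a point, and let $L_j$ be the cardinality of its orbit under $n^{-j}$. We have the transfer equation
\[
L_j=\frac{L_{j+1}}{\gcd(L_{j+1},n)}.
\]
If a prime $p$ divides both $n$ and some $L_j$, the $p$-adic valuations of $L_j,L_{j+1},\ldots$ are thus strictly increasing. This is impossible in a finite set. So all the $L_j$ are prime to $n$, and they are all equal to $L\coloneqq L_0$. It follows that each $n^{-j}$ preserves the $b$-orbit of our point and that $Ln^{-j}$ acts trivially on it.
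\end{proof}

When this action exists, we write $b^q$ for the permutation by which $q\in\Z[1/n]$ acts.

\subsection{Reversible addition}\label{sect: adder}

An \defin{item} is a pair $(r,a)\in I\coloneqq\{0,\ldots,n-1\}^2$. We call $r$ its \defin{digit} and $a$ its \defin{addend}. We set $\Zc\coloneqq\{0,1\}\times I$, and we call the first coordinate of $\zeta\in\Zc$ its \defin{carry}, denoted by $c(\zeta)$. Given $(c,(r,a))\in\Zc$, define a digit $r'$ and a carry $c'$ by
\begin{equation}\label{eq: addition}
r+a+c=r'+nc'.
\end{equation}
The involution $(c,r,a)\mapsto(1-c,n-1-r,n-1-a)$ changes $c'$ into $1-c'$. So $c'$ takes each of its two values $n^2$ times, and we can fix a permutation $G$ of $\Zc$ such that
\[
c\big(G(c,(r,a))\big)=c'.
\]
The map $(c,(r,a))\mapsto(c,(r',a))$ is a permutation of $\Zc$ as well. We define two further permutations $H$ and $\nu$ of $\Zc$ by
\begin{equation}\label{eq: HG}
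HG(c,(r,a))=(c,(r',a))\quad\text{and}\quad \nu(c,(r,a))=(1-c,(r,a)).
\end{equation}
Thus $G$ exposes the outgoing carry, while $H$ completes the addition and restores the incoming carry.

\section{A pre-action and its labels}\label{sect: pre-action}

\subsection{The machine}

A \defin{tape} of length $\ell\geq 0$ is a row of $\ell$ cells with a \defin{wall} $\#$ at each end. A \defin{configuration} on this tape consists of:
\begin{itemize}
\item in each cell, an item and a \defin{symbol}, which is the \defin{blank} $\square$ or one of the two \defin{marks} $0,1$;
\item a \defin{head}, which sits in one of the $\ell+1$ gaps and faces left or right. It has a \defin{state} among $F_0,F_1,E_0,E_1$, a carry $c\in\{0,1\}$, and one item, which is said to be in its \defin{hand}.
\end{itemize}
Walls count as symbols: a \defin{non-blank} symbol is a mark or a wall. The hand and the cells are the \defin{slots} of the configuration. Its \defin{skeleton} is what remains when one forgets the carry and all the items.

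Permutations of $\Zc$ act on the pair formed by the carry and the item in hand. To \defin{swap} is to exchange the item in hand with that of the cell ahead of the head. To \defin{turn} is to reverse the direction of the head without moving it. To \defin{cross} is to move the head over the cell ahead, keeping its direction.

Let $W$ be a permutation of $\Zc$, to be chosen in Section~\ref{sect: welding}. We define a map $T$ on configurations by the following table, where $o\in\{0,1\}$. The head performs the listed operations in order, rewrites the symbol ahead, and then turns or crosses.

\begin{center}
\small
\begin{tabular}{|c|c|c||l|c|c|c|}
\hline
rule & state & symbol ahead & operations & new symbol & move & new state\\
\hline
(T1) & $F_o$ & $\square$ & swap if $o=1$; $G$ & $o$ & turn & $F_1$\\
(T2) & $F_1$ & non-blank & $H$; $\nu$ & unchanged & turn & $E_0$\\
(T3) & $E_0$ & mark $o$ & $\nu$; swap & $\square$ & cross & $F_o$\\
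\hline
(T4) & $E_o$ & $\square$ & $\nu$; swap & $o$ & cross & $F_0$\\
(T5) & $F_0$ & non-blank & $\nu$; $G$ & unchanged & turn & $E_1$\\
(T6) & $E_1$ & mark $o$ & $H$; swap if $o=1$ & $\square$ & turn & $E_o$\\
\hline
(T7) & $E_o$ & $\#$ & $W$ if $o=1$ & unchanged & turn & $F_o$\\
\hline
\end{tabular}
\end{center}

Exactly one rule applies to each configuration, and the skeleton of $Tx$ only depends on that of $x$.

\begin{lemma}\label{lem: bijective}
The map $T$ permutes the configurations on each tape, and also their skeletons.
\end{lemma}

\begin{proof}
After a step, the symbol that was read is behind the head. The pair formed by the new state and the symbol behind is
\begin{gather*}
(F_1,o)\text{ for (T1)},\qquad (F_0,o)\text{ for (T4)},\qquad (F_o,\square)\text{ for (T3)},\qquad (F_o,\#)\text{ for (T7)},\\
(E_0,\text{non-blank})\text{ for (T2)},\qquad (E_1,\text{non-blank})\text{ for (T5)},\qquad (E_o,\square)\text{ for (T6)}.
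\end{gather*}
This pair determines the rule and the value of $o$, hence the previous skeleton. The operations on the carry and the items are invertible. So $T$ is injective on a finite set.
\end{proof}

The rules (T1)--(T6) define a partial bijection, which is our \defin{pre-action}. We call (T7) the \defin{welding rule}. It plays no role in the rest of this section.

\subsection{Sweeps}

\begin{definition}\label{def: initial}
A skeleton is \defin{initial of level $k$} if there are $k$ blank cells immediately ahead of the head, forming the \defin{window}, and one of the following holds:
\begin{itemize}
\item the state is $F_o$ and the symbol just before the window is non-blank;
\item the state is $E_o$ and the symbol just after the window is non-blank.
\end{itemize}
The symbols just before and just after the window are called the \defin{rear} and the \defin{front}. For $k=0$, they are the symbols behind and ahead of the head.
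\end{definition}

Set $s_0\coloneqq 0$ and $s_{k+1}\coloneqq 3s_k+3$.

\begin{lemma}\label{lem: sweeps}
Start from an initial skeleton of level $k$. After $s_k$ steps, none of which uses \textup{(T7)}, the head is at the other end of the window, with its original state and direction, and all symbols are as they were at the start.
\end{lemma}

We call this sequence of $s_k+1$ skeletons a \defin{sweep} of level $k$, and its \defin{type} is the initial state. We write $F_o^k$ or $E_o^k$ for such a sweep.

\begin{proof}
There is nothing to prove for $k=0$. We claim that the sweeps of level $k+1$ decompose as follows, in chronological order, where a bar indicates the opposite direction:
\begin{align}
F_o^{k+1}&:\quad F_o^k,\ \text{(T1)},\ \overline{F_1^k},\ \text{(T2)},\ E_0^k,\ \text{(T3)};\label{eq: F}\\
E_o^{k+1}&:\quad \text{(T4)},\ F_0^k,\ \text{(T5)},\ \overline{E_1^k},\ \text{(T6)},\ E_o^k.\label{eq: E}
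\end{align}
In state $F_o$, the head sweeps the first $k$ cells by induction. It marks the last cell with $o$ by (T1), so it can sweep back in state $F_1$. It bounces off the non-blank rear by (T2), and sweeps in state $E_0$ up to the mark. By (T3) it erases the mark, crosses the last cell and recovers the state $F_o$.

In state $E_o$, the head marks the first cell with $o$ and crosses it by (T4). It sweeps the last $k$ cells in state $F_0$, bounces off the non-blank front by (T5), and sweeps back to the mark in state $E_1$. By (T6) it erases the mark, turns and recovers the state $E_o$. It then sweeps the last $k$ cells once more.
\end{proof}

The three sweeps of level $k$ in \eqref{eq: F} or \eqref{eq: E} are the \defin{children} of the sweep of level $k+1$, which is their \defin{parent}. A sweep is \defin{maximal} if its rear and its front are both non-blank and if, in addition, it has type $F_o$ and its rear is a wall, or it has type $E_o$ and its front is a wall.

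\begin{lemma}\label{lem: parent}
Every sweep which is not maximal has a parent.
\end{lemma}

\begin{proof}
The table below lists all the non-maximal sweeps.
\begin{center}
\small
\begin{tabular}{|c|c|c||c|c|c|}
\hline
type & rear & front & type of parent & direction of parent & child\\
\hline
$F_o$ & non-blank & $\square$ & $F_o$ & same & first\\
$F_1$ & mark $o$ & non-blank & $F_o$ & opposite & second\\
$E_0$ & non-blank & mark $o$ & $F_o$ & same & third\\
$F_0$ & mark $o$ & non-blank & $E_o$ & same & first\\
$E_1$ & non-blank & mark $o$ & $E_o$ & opposite & second\\
$E_o$ & $\square$ & non-blank & $E_o$ & same & third\\
\hline
\end{tabular}
\end{center}
In each line, enlarge the window by the cell listed as $\square$ or as a mark $o$, and make this cell blank. With the indicated type and direction, we obtain an initial skeleton of the next level. By \eqref{eq: F} and \eqref{eq: E}, the given sweep is the indicated child of its sweep.
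\end{proof}

A configuration is \defin{ordinary} if its skeleton is initial of level $0$, that is, if it is a sweep of level $0$ by itself.

\begin{remark}\label{rem: ordinary}
If $x$ is not ordinary, then one of $T\inv x$ and $Tx$ is. Indeed, either $x$ has state $F_o$ and a blank behind, so it was produced by (T3) from an ordinary configuration; or it has state $E_o$ and a blank ahead, and (T4) makes it ordinary.
\end{remark}

\subsection{Frames and labels}

We now slow $T$ down. A configuration is \defin{slow} if it is ordinary and its carry is $1$. A \defin{point} is a pair $(x,e)$, where $x$ is a configuration and $e\in\{0,1\}$. We denote by $\Omega_\ell$ the finite set of points on the tape of length $\ell$, and we define a permutation $b$ of each $\Omega_\ell$ by
\[
b(x,0)\coloneqq\begin{cases}(x,1)&\text{if $x$ is slow,}\\ (Tx,0)&\text{otherwise,}\end{cases}
\qquad
b(x,1)\coloneqq\begin{cases}(Tx,0)&\text{if $x$ is slow,}\\ (x,1)&\text{otherwise.}\end{cases}
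\]
The points $(x,1)$ where $x$ is not slow are fixed, and we call them \defin{idle}. The \defin{entrance} of $x$ is $x\ent\coloneqq(x,0)$. Its \defin{exit} $x\ext$ is $(x,1)$ if $x$ is slow and $(x,0)$ otherwise. Thus $b(x\ext)=(Tx)\ent$ for every $x$.

\begin{definition}\label{def: frame}
A \defin{frame} of rank $k$ is the set of entrances, or the set of exits, of all the configurations with a given skeleton, together with an ordered list of $k$ distinct slots called its \defin{register}. The \defin{value} of a point $\xi$ of the frame is
\[
V(\xi)\coloneqq\sum_{i=1}^k r_in^{-i}\in[0,1),
\]
where $r_1,\ldots,r_k$ are the digits in the register. We denote by $\omega(\xi)$ the remaining data: the carry, the addends in the register, and the items in the other slots.
\end{definition}

The point $\xi$ is determined by $V(\xi)$ and $\omega(\xi)$, which can be prescribed independently. The \defin{truncation} of a frame of rank $k+1$ is the frame of rank $k$ obtained by removing the last slot from the register.

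\begin{definition}\label{def: translation}
A \defin{translation} between two frames of the same rank is a bijection $f$ of the form $f(\xi)=b^{\tau(\xi)}\xi$, with $\tau(\xi)\in\Z$, such that both $\omega(f\xi)$ and
\begin{equation}\label{eq: label}
\lambda\coloneqq\tau(\xi)+V(f\xi)-V(\xi)
\end{equation}
depend only on $\omega(\xi)$. We call $\lambda$ the \defin{label} of $f$.
\end{definition}

Translations can be composed, and labels then add up. Since $V(f\xi)\equiv V(\xi)+\lambda$ modulo $1$, a translation maps each level set of $\omega$ onto a level set of $\omega$.

To each sweep of level $k$ we attach two frames of rank $k$. Its \defin{initial frame} consists of the entrances over its first skeleton, and its \defin{final frame} of the exits over its last skeleton. To define their registers, list the hand and then the cells of the window by increasing distance from the head. One of these $k+1$ slots is \defin{spare}, and the other ones form the register, in the listed order. The spare slot is the hand, except in the initial frame of $F_0^k$ and the final frame of $E_0^k$, where it is the last slot of the list.

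Given addends $a_1,a_2,\ldots$, we define numbers $\theta_k=\theta_k(a_1,\ldots,a_k)\in n^{-k}\Z_{\geq 0}$ by
\begin{equation}\label{eq: theta}
\theta_0\coloneqq 0,\qquad \theta_{k+1}\coloneqq 3\theta_k+3+n^{-k}+a_{k+1}n^{-k-1}.
\end{equation}

\begin{proposition}[Labels of sweeps]\label{prop: labels}
Let $S$ be a sweep of level $k$.
\begin{enumerate}[label=(\arabic*)]
\item\label{it: label} Running $b$ along $S$ defines a translation from its initial frame to its final frame. This translation preserves the carry $c$, the spare item, the sequence $a_1,\ldots,a_k$ of addends in the register and the items in the cells outside the window. Its label is
\[
\theta_k(a_1,\ldots,a_k)+c\,n^{-k}.
\]
\item\label{it: child} If $S'$ is a child of $S$, then running $b$ from the start of $S$ to the start of $S'$ defines a translation from the truncated initial frame of $S$ to the initial frame of $S'$.
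\end{enumerate}
\end{proposition}

\begin{proof}
At level $0$, the configuration is ordinary and going from its entrance to its exit takes $c$ steps. Assume that \ref{it: label} holds at level $k$, and let $S$ have level $k+1$.

\smallskip
\emph{Positions of the items.} Write the items in the window of a sweep as a word, from rear to front, and insert the item in hand at the position of the head. The hand thus holds the first letter at the start and the last letter at the end. Denote the register by $\zz=z_1\cdots z_k$, the reversed word by $\zr$ and the spare item by $y$. If we keep the name of an item when its content changes, our conventions on registers say that the sweeps of level $k$ act by
\[
F_0^k\colon\ \zz y\mapsto\zr y,\qquad E_0^k\colon\ y\zz\mapsto y\zr,\qquad F_1^k,E_1^k\colon\ y\zz\mapsto\zr y.
\]
A swap followed by a crossing does not change the word. A swap followed by a turn exchanges two adjacent letters.

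Let $\zz u$ be the register of $S$ and $y$ its spare item. The children act on the first $k+1$ letters in \eqref{eq: F}, and on the last $k+1$ letters in \eqref{eq: E}. After each stage, the word is as follows.
\[
\begin{array}{c|ccccccc}
S&\text{start}&F_o^k&\text{(T1)}&\overline{F_1^k}&\text{(T2)}&E_0^k&\text{(T3)}\\ \hline
F_0^{k+1}&\zz uy&\zr uy&\zr uy&u\zz y&u\zz y&u\zr y&u\zr y\\
F_1^{k+1}&y\zz u&\zr yu&\zr uy&u\zz y&u\zz y&u\zr y&u\zr y\\[2mm]
S&\text{start}&\text{(T4)}&F_0^k&\text{(T5)}&\overline{E_1^k}&\text{(T6)}&E_o^k\\ \hline
E_0^{k+1}&y\zz u&y\zz u&y\zr u&y\zr u&yu\zz&yu\zz&yu\zr\\
E_1^{k+1}&y\zz u&y\zz u&y\zr u&y\zr u&yu\zz&uy\zz&u\zr y
\end{array}
\]
So all three children have register $\zz$, and the last column is the arrangement required by the final frame of $S$. Moreover, the three explicit steps apply $G$ and $H$ only when $u$ is in hand. They neither read nor modify the items of $\zz$, so each of them is a translation of rank $k$ with label $1$. Here we use that the last configuration in \eqref{eq: F} and the first one in \eqref{eq: E} are not ordinary, so that their entrances and exits coincide. This proves \ref{it: child}, and shows that $S$ defines a translation between its truncated frames.

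\smallskip
\emph{Carries.} Let $c$ be the initial carry, write $u=(r,a)$, and let $r',c'$ be given by \eqref{eq: addition}. Recall that each child preserves its carry and its spare item.

In \eqref{eq: F}, the first child has carry $c$. Rule (T1) produces $G(c,u)$, so the second child has carry $c'$. By \eqref{eq: HG}, rule (T2) then produces $(1-c,(r',a))$. The third child has carry $1-c$, and (T3) restores $c$.

In \eqref{eq: E}, the first child has carry $1-c$ because of (T4). Rule (T5) produces $G(c,u)$, so the second child has carry $c'$. Rule (T6) then produces $(c,(r',a))$, and the third child has carry $c$.

In both cases, the final carry is $c$, the item $u$ has become $(r',a)$, the item $y$ is unchanged, and the carries of the three children add up to $1+c'$.

\smallskip
\emph{The label.} Between the truncated frames, the label is therefore $3\theta_k+3+(1+c')n^{-k}$. When $u$ is put back in the register, the quantity \eqref{eq: label} increases by
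\[
(r'-r)n^{-k-1}=(a+c)n^{-k-1}-c'n^{-k}.
\]
The total is $\theta_{k+1}+cn^{-k-1}$, which depends on none of the $k+1$ digits. This proves \ref{it: label} at level $k+1$.
\end{proof}

\section{Welding}\label{sect: welding}

\subsection{Rounds}

Consider a tape with a symbol in each cell. A \defin{chamber} of level $k$ is a window of $k$ blank cells with a distinguished wall at one end and a non-blank symbol at the other. Starting from this wall in state $F_1$, the skeleton goes through the \defin{round}
\begin{equation}\label{eq: round}
F_1^k,\ \text{(T2)},\ \overline{E_0^k},\ \text{(T7)},\ F_0^k,\ \text{(T5)},\ \overline{E_1^k},\ \text{(T7)},
\end{equation}
after which it is back to its initial value. It does not come back earlier, since the state $F_1$ with a wall behind is produced only by (T7) with $o=1$.

By definition, every maximal sweep is one of the four sweeps of a round. Levels are bounded by the length of the tape, so Lemma~\ref{lem: parent} shows that every sweep descends from a maximal one. In view of Remark~\ref{rem: ordinary}, \emph{every skeleton belongs to a round}.

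The four explicit steps in \eqref{eq: round} move no item. They match the register of each final frame with that of the next initial frame: the spare slot is the last one on both sides of the step from $E_0$ to $F_0$, and it is the hand on both sides of the other three steps. The step from $E_0$ to $F_0$ performs no operation, and the other three only act on the carry and the spare item. Hence all four are translations with label $1$.

Let $\Phi$ be the initial frame of the first sweep of \eqref{eq: round}. The \defin{index} of $\xi\in\Phi$ is the element $\zeta\in\Zc$ obtained by applying $\nu H$ to its carry and its spare item. During the round, the pair formed by the carry and the spare item equals successively
\[
(\nu H)\inv\zeta,\qquad\zeta,\qquad\zeta,\qquad G\nu\,\zeta
\]
in the four sweeps. We accordingly define the \defin{weight}
\[
w(\zeta)\coloneqq c\big((\nu H)\inv\zeta\big)+2c(\zeta)+c(G\nu\,\zeta),
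\]
and we set $w(C)\coloneqq\sum_{\zeta\in C}w(\zeta)$ for $C\subseteq\Zc$. Proposition~\ref{prop: labels} now gives the following.

\begin{lemma}\label{lem: round}
A round defines a translation from $\Phi$ to itself, with label $4\theta_k+4+w(\zeta)n^{-k}$. It replaces the index $\zeta$ by $\pi(\zeta)$, where $\pi\coloneqq\nu H\,W\,G\nu$, and preserves the rest of $\omega$.\qed
\end{lemma}

\subsection{The welding lemma}

We may now forget the tape. We are left with a family of labeled arcs indexed by $\Zc$, and the end of the arc $\zeta$ is welded to the origin of the arc $\pi(\zeta)$. As $W$ is arbitrary, so is the permutation $\pi$.

\begin{lemma}[Welding lemma]\label{lem: welding}
One can choose $W$ so that each cycle $C$ of $\pi$ satisfies
\[
\abs C\equiv 0\quad\text{and}\quad w(C)\equiv\pm1\pmod n.
\]
\end{lemma}

\begin{proof}
Recall that $c(G\eta)$ is the outgoing carry of the addition \eqref{eq: addition} with input $\eta$. Since $H\inv=G(HG)\inv$, the number $c(H\inv\eta)$ is the outgoing carry of the addition with output $\eta$. It follows that
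\[
w(1,(r,0))=0+2+0=2\quad\text{and}\quad w(1,(0,1))=1+2+0=3,
\]
where the second equality comes from $(n-1)+1+0=0+n$. Therefore the set
\[
C_1\coloneqq\{(1,(r,0))\colon 1\leq r\leq n-1\}\cup\{(1,(0,1))\}
\]
has $n$ elements and weight $2n+1$. Exactly $n^2$ elements of $\Zc$ have carry $1$, so $w(\Zc)=4n^2$. The complement $C_2$ of $C_1$ thus has $2n^2-n$ elements and weight $4n^2-2n-1$. Take for $\pi$ any permutation whose cycles are $C_1$ and $C_2$, and set $W\coloneqq(\nu H)\inv\pi(G\nu)\inv$.
\end{proof}

We fix this choice of $W$ from now on.

\begin{proposition}\label{prop: orbits}
Let $\Phi$ be the frame above, for a chamber of level $k$. Let $\xi\in\Phi$, and let $C$ be the $\pi$-cycle of its index. The $b$-orbit of $\xi$ has cardinality
\begin{equation}\label{eq: N}
N=\abs C\,n^k(4\theta_k+4)+w(C)\equiv\pm1\pmod n.
\end{equation}
Consequently, $b$ extends to an action of $\Z[1/n]$ on each $\Omega_\ell$. Moreover, for $\xi\in\Phi$, the point $b^{V(\xi)}\xi$ depends only on $\omega(\xi)$.
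\end{proposition}

\begin{proof}
The number $N$ is an integer since $n^k\theta_k$ is, and the congruence follows from Lemma~\ref{lem: welding}. By Lemma~\ref{lem: round}, the orbit of $\xi$ comes back to $\Phi$ with the same $\omega$ exactly after $s\abs C$ rounds, for $s\geq 0$. Let $\xi_s=b^{\tau_s}\xi$ be the point reached at that time. Adding up the labels, we obtain
\begin{equation}\label{eq: return}
\tau_s+V(\xi_s)=V(\xi)+sNn^{-k}.
\end{equation}
As $N$ is prime to $n$, the numbers $V(\xi_s)$ run through all the $n^k$ possible values before repeating. So the first return to $\xi$ occurs for $s=n^k$, and then $\tau_s=N$.

Every point which is not idle lies in such an orbit, because every skeleton belongs to a round. Lemma~\ref{lem: phenotype} thus provides the action of $\Z[1/n]$, in which $Nn^{-k}$ acts trivially on the orbit of $\xi$. By \eqref{eq: return},
\[
b^{V(\xi_s)}\xi_s=b^{V(\xi_s)+\tau_s}\xi=b^{V(\xi)}\xi.
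\]
The last assertion follows, since the points $\xi_s$ exhaust the level set of $\omega$ containing $\xi$.
\end{proof}

\begin{remark}
For $n=2$, the pairs $(\abs C,w(C))$ are $(2,5)$ and $(6,11)$, while $\theta_0=0$ and $\theta_1\in\{4,9/2\}$. Formula \eqref{eq: N} gives the cardinalities quoted in the introduction.
\end{remark}

\section{Roots and embeddings}\label{}\label{sect: roots}

\subsection{Locality of the roots}

We say that a frame is \defin{flat} if, for $\xi$ in this frame, the point $b^{V(\xi)}\xi$ depends only on $\omega(\xi)$.

\begin{proposition}\label{prop: flat}
The initial frame of every sweep is flat.
\end{proposition}

\begin{proof}
The truncation of a flat frame is flat, because the removed digit becomes part of $\omega$. The image of a flat fr{a}me under a translation $f$ is flat as well. Indeed, $f$ maps level sets of $\omega$ onto level sets of $\omega$, and \eqref{eq: label} gives
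\[
b^{V(f\xi)}f\xi=b^{\lambda}\,b^{V(\xi)}\xi.
\]
The initial frame of the first sweep of a round is flat by Proposition~\ref{prop: orbits}. Those of the three other sweeps are its images under translations. So the statement holds for maximal sweeps. It passes from a parent to its children by Proposition~\ref{prop: labels}\ref{it: child}, and every sweep descends from a maximal one.
\end{proof}

The \defin{$R$-view} of a point $(x,e)$ consists of the bit $e$, the head with all its data, and the $R$ nearest cells on each side. If a side has fewer than $R$ cells, the view contains all of them and shows the wall. A family of maps $\Omega_\ell\to\Omega_\ell$, $\ell\geq0$, is \defin{local} if there is an $R$, independent of $\ell$, such that the image of any point is obtained by rewriting its $R$-view (and moving the head inside it) in a way that depends only on this view. The maps $b$ and $b\inv$ are local, hence so are all the integer powers of $b$.

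\begin{theorem}\label{thm: local}
For every $q\in\Z[1/n]$, the map $b^q$ is local.
\end{theorem}

\begin{proof}
Since $b^{q}=b^{-1}b^{q+1}$ and compositions of local maps are local, it is enough to treat $q=n^{-j}$.

We first claim that there is a constant $D=D(j,n)$ such that every point $\xi$ satisfies at least one of the following:
\begin{enumerate}[label=(\alph*)]
\item\label{it: short} the orbit of $\xi$ has at most $D$ points;
\item\label{it: long} for some integer $s$ with $\abs s\leq D$, the point $b^s\xi$ lies in the initial frame of a sweep of level $j$.
\end{enumerate}
Idle points satisfy \ref{it: short}. By Remark~\ref{rem: ordinary}, any other point is a bounded number of steps away from a sweep of level $0$. Take successive parents of this sweep. If we reach level $j$, then \ref{it: long} holds, because a sweep of level $j$ lasts at most $2s_j+1$ steps of $b$. Otherwise, we reach a maximal sweep of level $k<j$. Then \ref{it: short} holds, because \eqref{eq: theta} and \eqref{eq: N} bound $N$ in terms of $k$ and $n$. This proves the claim.

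Whether a point lies in the initial frame of a sweep of level $j$ can be read from its $(j+1)$-view, and so can the register of this frame. Hence there is an $R$, depending only on $j$ and $n$, such that the $R$-view of $\xi$ tells us whether \ref{it: short} holds, gives the cardinality of the orbit if it does, and gives the least $s$ as in \ref{it: long} if it does not.

If the orbit has $N\leq D$ points, then $b^q\xi=b^i\xi$, where $0\leq i<N$ satisfies $n^ji\equiv1$ modulo $N$.

Otherwise, set $\eta\coloneqq b^s\xi$. Let $\varepsilon\coloneqq1$ if $V(\eta)=0$ and $\varepsilon\coloneqq 0$ if not. Let $\eta'$ be the point of the same frame such that
\[
\omega(\eta')=\omega(\eta)\quad\text{and}\quad V(\eta')=V(\eta)-n^{-j}+\varepsilon.
\]
Proposition~\ref{prop: flat} gives $b^{V(\eta)}\eta=b^{V(\eta')}\eta'$, that is, $b^q\eta=b^\varepsilon\eta'$. Hence
\[
b^q\xi=b^{\varepsilon-s}\eta'.
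\]
The passage from $\eta$ to $\eta'$ only reads and rewrites the $j$ digits of the register. In both cases, $b^q\xi$ is thus computed within a view whose radius depends only on $j$ and $n$.
\end{proof}

\subsection{From tapes to the full shift}\label{sect: proofs}

\begin{theorem}\label{thm: full shift}
There is an alphabet $A$ with $38n^2$ letters such that $\Z[1/n]$ embeds in $\Aut(A^\Z)$.
\end{theorem}

\begin{proof}
The alphabet has two kinds of letters. A \emph{cell letter} consists of a symbol in $\{\square,0,1\}$, an item and an arrow $\rightarrow$ or $\leftarrow$. A \emph{head letter} consists of a state, a direction, a carry, an item and a bit $e$. There are $6n^2$ letters of the first kind and $32n^2$ of the second.

Given $u\in A^\Z$, the \emph{block} of an occurrence of a head letter is the interval formed by this letter, the maximal run of $\rightarrow$-cells on its left and the maximal run of $\leftarrow$-cells on its right. Distinct blocks are disjoint. The possible contents of a block of length $\ell+1$ correspond bijectively to the points of $\Omega_\ell$.

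Let $Y\subseteq A^\Z$ be the shift-invariant set of sequences all of whose blocks are finite. It contains the periodic sequences, so it is dense. For $q\in\Z[1/n]$ and $u\in Y$, let $\varphi_q(u)$ be obtained by applying $b^q$ to each block and leaving the other letters unchanged. The last letter of a block is never a $\rightarrow$-cell and its first letter is never a $\leftarrow$-cell. So the blocks of $\varphi_q(u)$ occupy the same intervals as those of $u$. It follows that $q\mapsto\varphi_q$ is an action of $\Z[1/n]$ on $Y$, which commutes with the shift.

Let $R$ be the radius given by Theorem~\ref{thm: local} for $b^q$. A letter can only change if it is at distance at most $R$ from the head of its block. The $R$-view of this head is determined by the letters at distance at most $R+1$ from it. Hence $\varphi_q(u)_0$ depends only on the restriction of $u$ to $[-2R-1,2R+1]$. Each $\varphi_q$ therefore extends to a continuous map of $A^\Z$ commuting with the shift. By density, the relations $\varphi_0=\mathrm{id}$ and $\varphi_{q+q'}=\varphi_q\varphi_{q'}$ hold on all of $A^\Z$. We have obtained a homomorphism $\Z[1/n]\to\Aut(A^\Z)$.

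There are chambers of every level $k$, and $N\geq n^k$ in \eqref{eq: N}. So $\varphi_1$ has infinite order. Since every non-trivial subgroup of $\Z[1/n]$ contains a non-zero integer, our homomorphism is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thintro: main}]
Combine Theorem~\ref{thm: full shift} with Theorem~\ref{thm: cited}, and let $\beta_j$ be the image of $n^{-j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thintro: minimax}]
Residual finiteness is necessary by Theorem~\ref{thm: cited}. Conversely, let $\Lambda$ be a residually finite abelian minimax group. Its torsion subgroup $\Lambda_0$ satisfies the minimal condition on subgroups and contains no Prüfer group, so it is finite. Choose a finite quotient $K$ of $\Lambda$ into which $\Lambda_0$ injects. Then $\Lambda$ embeds in $K\times\Lambda/\Lambda_0$.

The torsion-free group $\Lambda/\Lambda_0$ contains a subgroup $\Z^d$ whose quotient is a torsion group involving finitely many primes. If $n\geq2$ is divisible by all of these primes, then $\Lambda/\Lambda_0$ embeds in $\Z[1/n]^d$.

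Let $A$ be given by Theorem~\ref{thm: full shift}. The group $K\times\Z[1/n]^d$ acts faithfully by automorphisms on the full shift
\[
(K\times A^d)^\Z=K^\Z\times(A^\Z)^d,
\]
where $K$ translates the letters of the first factor. We conclude by Theorem~\ref{thm: cited}.
\end{proof}

\end{document}
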